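\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\makeatletter
\renewcommand\paragraph{\@startsection{paragraph}{4}\z@{-\medskipamount}{-\fontdimen2\font}{\normalfont\bfseries}}
\makeatother
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\RSB}{\mathrm{RSB}}

\title[Zero-Freeness and Counting for Erd\H{o}s--R\'enyi Graphs]{Zero-Freeness and Counting for Erd\H{o}s--R\'enyi Graphs\\ up to the Replica Symmetry Breaking Threshold}
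\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen, Wang and Zhang proved zero-freeness and deterministic approximate counting up to the replica symmetry breaking threshold for the hardcore and antiferromagnetic Potts models on random regular graphs. They asked whether this extends to $G(n,d/n)$ and to other diluted models. We show that the answer depends on the model.

For the antiferromagnetic Potts model and proper colorings of $G(n,d/n)$, both conclusions hold up to the exact threshold, for all $d$ and $q$. This follows from a theorem on symmetric random factor graphs that also covers hypergraph coloring, NAE-SAT, XORSAT and diluted spin glasses. The running time is $n\,((\log n)/\eps)^{O(1)}$. The same bound holds on random regular graphs, which answers a second question of those authors.

For the hardcore model on $G(n,d/n)$, zero-freeness is false: the zeros become dense in $\mathbb C$ for every $d>0$. Counting is nevertheless possible. For large $d$ we give a deterministic polynomial-time approximation scheme at fugacities up to $(\e^2/2-o_d(1))\,d/\log d$, and for independent sets of every size up to within $o_d(1)\,n/d$ of the independence number.
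\end{abstract}

\maketitle

\section{Introduction}

A diluted mean-field model puts a spin on each vertex of a sparse random graph or hypergraph and lets the spins interact along the edges. The two standard ensembles are the random $d$-regular graph and the Erd\H{o}s--R\'enyi graph $G(n,d/n)$.

\paragraph{Replica symmetry and complex zeros.}
When the interaction is weak, the free energy of such a model is given by the Bethe formula. The formula stops being valid at the condensation, or replica symmetry breaking (RSB), threshold~\cite{KMRSZ07}. Following Yang and Lee~\cite{YL52}, one expects the complex zeros of the partition function to keep away from the real axis until this happens. A statement of this kind also gives a counting algorithm, through Barvinok's interpolation~\cite{Bar16,PR17}. Chen, Wang and Zhang~\cite{CWZ26} proved it on random regular graphs for the hardcore model, the antiferromagnetic Potts model and colorings. The Ising case was obtained independently in~\cite{BHLLR26}.

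\paragraph{Beyond regular graphs.}
On $G(n,d/n)$ the degrees are unbounded and $\log Z$ fluctuates on the scale $\sqrt n$. The first open problem of \cite[Section~6]{CWZ26} can be put as follows.
\begin{center}
\emph{Do zero-freeness and deterministic counting reach the RSB threshold\\ on $G(n,d/n)$ and in other diluted models?}
\end{center}

\subsection{Our Results}
We write $D(S,\eta)$ for the open $\eta$-neighborhood of $S\subseteq\mathbb C$, and w.h.p.\ for probability $1-o_n(1)$. In algorithmic statements the model parameters are fixed rationals, the output has relative error at most $\eps$, and the guarantee holds w.h.p.\ for all $\eps\in(0,1)$ at once.

\paragraph{Antiferromagnetic Potts model.}
Let $Z_{G,q}(\beta)=\sum_{\sigma:V\to[q]}\beta^{m_G(\sigma)}$, where $m_G(\sigma)$ counts monochromatic edges. Say that $(d,\beta)$ is \emph{replica symmetric} if, for $G\sim G(n,d/n)$,
\[
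 \frac1n\log Z_{G,q}(\beta)\longrightarrow\log q+\frac d2\log\frac{q-1+\beta}{q}\qquad\text{in probability.}
\]
Let $\beta_\RSB(d,q)$ be the infimum of such $\beta\in(0,1]$, and let $d_\RSB(q)$ be the supremum of the $d$ for which $(d,0)$ is replica symmetric. These thresholds were determined in \cite[Theorems~1.1 and~1.2]{CKPZ18}. For large $q$, $d_\RSB(q)=(2q-1)\log q-2\log2+o_q(1)$~\cite{BCHRV16}.

\begin{theorem}[Potts model and colorings]\label{thm:potts}
Fix $d>0$ and $q\ge2$, and let $G\sim G(n,d/n)$.
\begin{enumerate}
\item If $\beta_\RSB(d,q)<\beta_0<1$, there is $\eta>0$ such that w.h.p.\ $Z_{G,q}$ has no zero in $D([\beta_0,1],\eta)$.
\item If $q\ge3$ and $d<d_\RSB(q)$, the same holds with $\beta_0=0$.
\end{enumerate}
In both cases a deterministic algorithm approximates $Z_{G,q}(\beta_0)$ in time $n\,((\log n)/\eps)^{O(1)}$. No such $\eta$ exists if $0<\beta_0<\beta_\RSB(d,q)$, or if $\beta_0=0$ and $d>d_\RSB(q)$.
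\end{theorem}

\paragraph{General symmetric models.}
Fix $q,k\ge2$. Let $\psi:[q]^k\to[0,\infty)$ be a random weight function whose law has finite support and is invariant under permuting the coordinates. We assume two conditions of the kind used in~\cite{CKPZ18,CEJKK18}.
\begin{itemize}
\item[(SYM)] For every $\psi$ in the support, the average of $\psi(\tau)$ over $\tau$ with any one coordinate fixed is $1$.
\item[(BAL)] $\sum_\tau\E[\psi(\tau)]\prod_{i}\rho(\tau_i)\le1$ for every distribution $\rho$ on $[q]$.
\end{itemize}
Under the law $\QQ_d$, an instance $G$ has $\mathrm{Poisson}(dn/k)$ independent constraints $e$. Each consists of a copy $\psi_e$ of $\psi$ and a uniform tuple $(v_1,\dots,v_k)\in[n]^k$. Let $\mathcal G(n,d)$ be this law conditioned on being \emph{simple}: no constraint repeats a variable and, when $k=2$, there are no parallel edges. This event has a positive limiting probability. Put
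\[
 g_e(\sigma)=\psi_e(\sigma_{v_1},\dots,\sigma_{v_k})-1,\qquad
 W_z(\sigma)=\prod_{e\in G}\bigl(1+zg_e(\sigma)\bigr),\qquad
 \cZ_G(z)=q^{-n}\sum_\sigma W_z(\sigma).
\]
Thus $z=1$ is the model itself and $z=0$ is infinite temperature. The model is \emph{replica symmetric at $d$} if $n^{-1}\log\cZ_G(1)\to0$ in probability under $\mathcal G(n,d)$. It is \emph{nondegenerate} if all two-coordinate marginals of every $\psi$ are strictly positive, or if it is proper $q$-coloring with $q\ge3$.

\begin{theorem}[Symmetric models]\label{thm:general}
Assume \textup{(SYM)} and \textup{(BAL)}. Let $d>0$, $t\in(0,1]$ and $G\sim\mathcal G(n,d)$.
\begin{enumerate}
\item Suppose the model is replica symmetric at some $d_0>td$. If $t=1$, suppose also that it is nondegenerate. Then for some $\eta>0$, w.h.p.\ $\cZ_G$ has no zero in $D([0,t],\eta)$. Moreover, a deterministic algorithm approximates $\cZ_G(t)$ in time $n\,((\log n)/\eps)^{O(1)}$.
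\item Conversely, if w.h.p.\ $\cZ_G$ has no zero in $D([0,t],\eta)$, then $n^{-1}\log\cZ_G(t)\to0$ in probability.
\end{enumerate}
\end{theorem}

For nondegenerate models, the zero-free range at $t=1$ therefore ends exactly where replica symmetry ends. The hypotheses on $\psi$ hold for hypergraph $q$-coloring, NAE-SAT and XORSAT with $k\ge3$, and for diluted $\pm J$ $k$-spin glasses. We need no variational formula and no convexity assumption of the type (POS) in~\cite{CKPZ18}.

\paragraph{Hardcore model.}
Let $i_s(G)$ be the number of independent sets of size $s$, and $Z_G(\lambda)=\sum_si_s(G)\lambda^s$. For this model the first half of the question has a negative answer.

\begin{theorem}[Dense zeros]\label{thm:dense}
For every $d>0$ and every nonempty open $U\subseteq\mathbb C$, w.h.p.\ $Z_{G(n,d/n)}$ has a zero in $U$. If $d>1$, so does the partition function of the giant component.
\end{theorem}

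The second half survives, by a different method.

\begin{theorem}[Counting independent sets]\label{thm:hc}
For every $\delta>0$ and all sufficiently large $d$, there is a deterministic algorithm that, on $G\sim G(n,d/n)$, approximates in time $(n/\eps)^{O_{d,\delta}(1)}$
\begin{enumerate}
\item $i_s(G)$, for every $s\le(2\log d-2\log\log d+2-2\log2-\delta)\,n/d$;
\item $Z_G(\lambda)$, for $0<\lambda\le(\e^2/2-\delta)\,d/\log d$.
\end{enumerate}
\end{theorem}

By Frieze's theorem~\cite{Fri90}, part~(1) cannot hold with a positive constant in place of $-\delta$ except trivially, because such sets w.h.p.\ do not exist for large $d$. Both ranges match the asymptotic expansions of the RSB threshold given in~\cite{CWZ26} for regular graphs. Unlike Theorem~\ref{thm:potts}, this result is sharp only as $d\to\infty$. We do not reach an exact hardcore threshold at fixed $d$.

\paragraph{Random regular graphs.}
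The algorithms of~\cite{CWZ26} take time $(n/\eps)^{C}$, with $C$ depending on the distance to the threshold. The third open problem there asks for a universal exponent on $n$.

\begin{corollary}\label{cor:regular}
On random $d$-regular graphs, throughout the ranges of \cite[Corollaries~1.3 and~1.5]{CWZ26}, the hardcore and Potts partition functions can be approximated deterministically in time $n\,((\log n)/\eps)^{O(1)}$.
\end{corollary}

\subsection{Related Work}

\paragraph{Algorithms on $G(n,d/n)$.}
Correlation decay counts weighted independent sets up to the uniqueness threshold $\lambda\sim\e/d$~\cite{Wei06,SSSY17}. Schiller~\cite{Sch26} proves rapid mixing beyond uniqueness, but local dynamics is exponentially slow above density $(1+o_d(1))\log d/d$~\cite{CE15}. That is half of the density in Theorem~\ref{thm:hc}. For colorings, Glauber dynamics is known to mix when $q\ge(1+o(1))d$~\cite{LY26,Sch26}. Galanis and Zhang~\cite{GZ26} sample for $q\ge d/\log d$ and large $d$, which is asymptotically half of the degree range of Theorem~\ref{thm:potts}. We do not address sampling.

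\paragraph{Real parameters.}
The limiting law of the partition function below condensation was found in~\cite{CEJKK18,CKM20}. These papers also prove the Kesten--Stigum bound of Lemma~\ref{lem:KS} under their own hypotheses.

\section{Technical Overview and Organization}

\subsection{Zero-Freeness from the Free Energy}
We keep the outline of~\cite{CWZ26}: concentrate the planted overlap exponentially, truncate, bound a complex second moment, and identify the limit. Two steps are done differently. In Section~\ref{sec:overlap}, the Bethe functional and the pinning analysis are replaced by a hypothesis test on held-out constraints. A replica correlated with the planted configuration would distinguish the planted law from the null law with exponentially small error, and replica symmetry forbids this. In Section~\ref{sec:zero}, the limit is identified from Taylor coefficients at $0$, as in the tightness method of Bordenave, Chafa\"{\i} and Garc\'{\i}a-Zelada~\cite{BCG22}. This avoids small subgraph conditioning.

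\subsection{Counting without Zero-Freeness}
Theorem~\ref{thm:dense} is proved in Section~\ref{sec:dense}. For Theorem~\ref{thm:hc} (Section~\ref{sec:hc}) we run a vertex-deletion recursion in the style of Weitz~\cite{Wei06} and measure its error in mean square over the random graph. A vertex has about $d$ neighbors, each of influence about $(\log d)/d$. Errors of mean zero therefore shrink by roughly $d^{-1/2}$, while a common bias grows by a factor of order $\log d$. We remove the bias by fixing the size of the independent set, so that the average marginal is known exactly. The remaining global averages are computed locally along an expander.

\subsection{Preliminaries}
Constants $c,C>0$ do not depend on $n$, and $n$ is large. We use three standard facts about a Poisson process $G$ of intensity $\nu$ and total mass $O(n)$. First, $\E\prod_{e\in G}f(e)=\exp\int(f-1)\,d\nu$. Second, if adding a point changes $F(G)$ by at most $L$, then for each $\eps>0$
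\begin{equation}\label{eq:conc}
 \Pr[\,|F-\E F|>\eps n\,]\le\e^{-cn},
\end{equation}
where $c$ depends only on $\eps$, $L$ and the mass bound. Third, replacing $\nu$ by $\nu'$ changes $\E F$ by at most $L\|\nu-\nu'\|_1$.

Functions on $[q]^r$ carry the inner product of the uniform measure. If $(\sigma^1,\dots,\sigma^r)$ has empirical distribution $\rho$ on $[q]^r$, its \emph{deviation} is $\Delta=q^r\rho-1$. The tuple is \emph{$\delta$-balanced} if $\|\Delta\|\le\delta$. All but an exponentially small fraction of tuples are.

Let $g_{12}(a,b)$ be the average of $\psi(\tau)-1$ given $\tau_1=a,\tau_2=b$. Let $\Phi=\Phi_\psi$ be the operator $(\Phi f)(a)=q^{-1}\sum_bg_{12}(a,b)f(b)$. By (SYM) it is a doubly stochastic matrix minus the projection onto constants, so $\|\Phi\|\le1$. Put
\[
 \bar\Phi=\E\Phi,\qquad \Xi=\E[\Phi\otimes\Phi],\qquad \kappa=\|\Xi\|.
\]
Both operators are symmetric, and we also view $\Xi$ as the map $X\mapsto\E[\Phi X\Phi^{\mathsf T}]$. Write $\E_e$ for the average over one random constraint. Expanding in the deviation of $\sigma$, respectively of $(\sigma,\sigma')$, the linear terms vanish by (SYM), and
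\begin{equation}\label{eq:AR}
\begin{aligned}
 A(\sigma)&:=\E_eg_e(\sigma)=\tbinom k2\av{\Delta,\bar\Phi\Delta}+O(\|\Delta\|^3),\\
 R(\sigma,\sigma')&:=\E_e[g_e(\sigma)g_e(\sigma')]=\tbinom k2\av{\Delta,\Xi\Delta}+O(\|\Delta\|^3).
\end{aligned}
\end{equation}
Condition (BAL) says $A\le0$. In particular $\bar\Phi$ is negative semidefinite.

\section{Exponential Concentration of the Planted Overlap}\label{sec:overlap}

Assume the hypotheses of Theorem~\ref{thm:general}(1), and put $m=dn/k$ and $m_0=d_0n/k$. For $x\in[0,1]$ and a tuple $\vec\sigma$ of $r\in\{1,2\}$ configurations, the \emph{planted law} $\PP^{d,x}_{\vec\sigma}$ multiplies the intensity of each constraint $e$ under $\QQ_d$ by $\prod_j(1+xg_e(\sigma^j))$. Then
\begin{equation}\label{eq:tilt}
 \prod_jW_x(\sigma^j)\,d\QQ_d=\exp\Bigl(m\,\E_e\Bigl[\prod_j(1+xg_e(\sigma^j))-1\Bigr]\Bigr)\,d\PP^{d,x}_{\vec\sigma}.
\end{equation}
The exponential factor is $\e^{O(\delta n)}$ for $\delta$-balanced tuples. It is at most $1$ when $r=1$, so $\E\cZ(x)\le1$. Fix $B$ so that $|G|\le Bn$ with probability $1-\e^{-n}$ under all these laws, at degrees $d$ and $d_0$.

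By replica symmetry there is $p_0>0$ such that, for every $\eps>0$ and $x\in[0,t]$, and large $n$,
\begin{equation}\label{eq:lower}
 \QQ_{d_0}[\cZ(1)\ge\e^{-\eps n}]\ge3p_0,\qquad \QQ_d[\cZ(x)\ge\e^{-\eps n}]\ge2p_0 .
\end{equation}
The first bound holds because simplicity has probability bounded below. For the second, keep each constraint of $G\sim\QQ_d$ with probability $x$, and add independent constraints to reach $G_0\sim\QQ_{d_0}$. By (BAL), $\E[\cZ_{G_0}(1)\mid G]\le\cZ_G(x)$. Now apply Markov's inequality given $G$.

Let $\cZ^{(r)}_\delta(x)$ be the sum of $q^{-rn}\prod_jW_x(\sigma^j)$ over $\delta$-balanced $r$-tuples.

\begin{lemma}[Planted upper tail]\label{lem:tail}
Fix $\eps>0$, and let $\cE_x=\{\cZ(x)\le\e^{\eps n},\ |G|\le Bn\}$. For every sufficiently small $\delta>0$ there is $c>0$, independent of $x\in[0,1]$, with the following property. If $\QQ_d[\cZ^{(r)}_\delta(x)\ge\e^{-\delta n}]\ge p_0$, then $\PP^{d,x}_{\vec\sigma}(\cE_x^c)\le\e^{-cn}$ for every $\delta$-balanced $r$-tuple. The same holds with $d_0$ in place of $d$.
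\end{lemma}

\begin{proof}
Choose $s\in(0,1)$ with $(1-s)^{-B}\le\e^{\eps/4}$, and put $F=\log\cZ((1-s)x)$. We have $1+(1-s)xg=(1-s)(1+xg)+s$. Hence adding a constraint changes $F$ by $O_s(1)$ uniformly in $x$, and $\cZ(x)\le\e^{\eps n/4+F}$ when $|G|\le Bn$.

By Markov's inequality $F\le\eps n/4$ w.h.p.\ under $\QQ_d$. So $\E[\cZ^{(r)}_\delta(x)\one_{F\le\eps n/4}]\ge p_0\e^{-\delta n}/2$. By \eqref{eq:tilt}, some $\delta$-balanced tuple gives $\{F\le\eps n/4\}$ planted probability at least $\e^{-C\delta n}$. For small $\delta$, \eqref{eq:conc} forces the planted mean of $F$ for this tuple to be at most $3\eps n/8$.

After permuting variables, the intensities of any two $\delta$-balanced tuples differ by $O(\delta n)$ in $\ell_1$. So the mean is at most $\eps n/2$ for all of them. Apply \eqref{eq:conc} again.
\end{proof}

Let $\PP$ be the law of $(\sigma,G_0)$, where $\sigma$ is uniform and $G_0\sim\PP^{d_0,1}_\sigma$.

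\begin{lemma}[No exponentially good test]\label{lem:contig}
For every $a>0$ there is $c>0$ such that any event $T$, determined by $G_0$ and independent randomness, with $\QQ_{d_0}(T)\le\e^{-an}$ satisfies $\PP(T)\le\e^{-cn}$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:tail} at degree $d_0$ with $r=1$, $x=1$ and $\eps=a/3$. Its hypothesis follows from \eqref{eq:lower}, since unbalanced configurations have exponentially small expected weight. By \eqref{eq:tilt},
\[
 \PP(T)\le\e^{-cn}+\e^{C\delta n}\,\E_{\QQ_{d_0}}[\cZ(1)\one_{\cE_1\cap T}]\le\e^{-cn}+\e^{(C\delta-2a/3)n}.
\]
Take $\delta$ small.
\end{proof}

Let $\mu_x\propto W_x$ be the Gibbs measure of $G$, taken to be uniform if $\cZ(x)=0$.

\begin{lemma}[Overlap bound]\label{lem:overlap}
For every $\delta>0$ there is $c_1>0$ such that, for all $x\in[0,t]$,
\[
 \E_{\QQ_d}\bigl[\cZ(x)\,\mu_x^{\otimes2}(|R|>\delta)\bigr]\le\e^{-c_1n}.
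\]
\end{lemma}

\begin{proof}
Split the constraints of $G_0$ independently at random into $G_1$ and $G_2$, with null masses $xm$ and $h=m_0-xm$. Here $h\ge(d_0-td)n/k$. Let $G$ be $G_1$ together with an independent sample of $\QQ_{(1-x)d}$, and draw $\sigma'$ from the Gibbs measure $\mu_x$ of $G$. Define
\[
 T=\Bigl\{\Bigl|\sum_{e\in G_2}g_e(\sigma')-hA(\sigma')\Bigr|>h\delta/2\Bigr\}.
\]
Under $\QQ_{d_0}$, $G_2$ is independent of $\sigma'$. So \eqref{eq:conc} gives $\QQ_{d_0}(T)\le\e^{-an}$ with $a$ independent of $x$.

Under $\PP$ and given $\sigma$, we have $G\sim\PP^{d,x}_\sigma$, and $G_2$ is independent of $(G,\sigma')$. The sum in $T$ now has conditional mean $hA(\sigma')+hR(\sigma,\sigma')$. By \eqref{eq:conc}, $\PP(|R(\sigma,\sigma')|>\delta)\le2\PP(T)$, which is exponentially small by Lemma~\ref{lem:contig}. By \eqref{eq:tilt} with $r=1$, this probability bounds the expectation in the statement.
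\end{proof}

The same test gives local stability. The estimator below is the one behind robust reconstruction on trees~\cite{JM04}.

\begin{lemma}[Kesten--Stigum bound]\label{lem:KS}
We have $d_0(k-1)\kappa\le1$. Consequently $t^2d(k-1)\kappa<1$.
\end{lemma}

\begin{proof}
Suppose not, and choose $d_1<d_0$ with $\theta=d_1(k-1)\kappa>1$. The map $\Xi$ preserves positive semidefinite matrices. By Perron--Frobenius, $\Xi X=\kappa X$ for some nonzero positive semidefinite $X$. Let $s_a=q\one_{\{a\}}-1$, so that $\av{s_a,f}=f(a)$ for $f$ of mean zero.

Split $G_0$ into $G_1$, of degree $d_1$, and $G_2$, of null mass $h=(d_0-d_1)n/k$. Let $U$ contain each variable independently with probability $\xi$. Under $\PP$, $(G_1,\sigma,U)$ converges locally in probability to a Galton--Watson tree. In this tree each variable has $\mathrm{Poisson}(d_1)$ child constraints with independent weight functions. It occupies their first slot, and the other spins are drawn in proportion to $\psi_e$. Define
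\[
 y^{0}_v=\xi^{-1}\one_{v\in U}Xs_{\sigma_v},\qquad
 y^{\ell+1}_v=\theta^{-1}\sum_{e\text{ child of }v}\ \sum_{j=2}^k\Phi_e^{(j)}y^{\ell}_{v_j},
\]
where $\Phi^{(j)}_e$ is the operator of slots $1$ and $j$. Given $\sigma_v=a$ and $\psi_e$, the mean of $s_{\sigma_{v_j}}$ is $(\Phi_e^{(j)})^{\mathsf T}s_a$. By induction, $\E[y_v^\ell\mid\sigma_v=a]=Xs_a$.

Given the spins, different children are independent and have bounded means. Without conditioning on $\sigma_v$, the spin $\sigma_{v_j}$ is uniform and independent of $\psi_e$. Therefore $\Sigma_\ell=\E[y^\ell\otimes y^\ell]$ satisfies
\[
 \Sigma_{\ell+1}=\theta^{-2}d_1(k-1)\,\Xi\Sigma_\ell+O(1),
\]
with the $O(1)$ independent of $\xi$ and $\ell$. The linear map has norm $1/\theta<1$. So $\E\|y^\ell\|^2\le C_0$ for some $\ell=\ell(\xi)$, where $C_0$ does not depend on $\xi$.

Let $y_v=y_v^\ell\one\{\|y^\ell_v\|\le K\}$. Its conditional means are $Xs_a+O(1/K)$. Use this rule on $G_1$, with $y_v=0$ when the depth-$\ell$ neighborhood of $v$ is not a tree. Put $\varphi_e=\av{y_{v_1},\Phi_ey_{v_2}}$, so that $|\varphi_e|\le K^2$. By local convergence, $\E_e[g_e(\sigma)\varphi_e]$ converges in $\PP$-probability to
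\[
 \E\tr(X\Phi X\Phi^{\mathsf T})+O(1/K)=\kappa\tr X^2+O(1/K).
\]
Fix $K$ and $b>0$, independent of $\xi$, so that this limit is at least $2b$.

Let $T$ be the event that $|U|\le2\xi n$ and that, for some assignment of spins to $U$, the resulting $\varphi$ satisfies $|\sum_{e\in G_2}\varphi_e-h\E_e\varphi_e|>hb/2$. The true assignment shows that $\PP(T)\to1$. On the other hand \eqref{eq:conc} gives $\QQ_{d_0}(T)\le q^{2\xi n}\e^{-an}$, with $a$ independent of $\xi$. For small $\xi$ this contradicts Lemma~\ref{lem:contig}.
\end{proof}

\section{Zero-Freeness and Counting for Symmetric Models}\label{sec:zero}

\subsection{The Complex Second Moment}
The truncation event below is the one used in~\cite{CWZ26}.

\begin{lemma}\label{lem:second}
There are $\eta>0$ and events $\cE$ with $\QQ_d(\cE)\to1$ such that $\E_{\QQ_d}[|\cZ(z)|^2\one_\cE]=O(1)$ uniformly for $z\in D([0,t],\eta)$.
\end{lemma}

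\begin{proof}
\emph{Step 1: Near pairs.}
For a pair with empirical distribution $\rho$ and deviation $\Delta$, the Poisson formula gives
\[
 \bigl|\E[W_z(\sigma)\overline{W_z(\sigma')}]\bigr|=\e^{nJ},\qquad
 J=\frac dk\bigl(\Re z\,(A(\sigma)+A(\sigma'))+|z|^2R(\sigma,\sigma')\bigr).
\]
Let $I(\rho)=\frac12\|\Delta\|^2+O(\|\Delta\|^3)$ be the relative entropy of $\rho$ from the uniform law. By \eqref{eq:AR}, $A\le0$ and Lemma~\ref{lem:KS}, there are $\delta_0,\eta_0,\gamma>0$ such that
\begin{equation}\label{eq:gap}
 J-I(\rho)\le-\gamma\|\Delta\|^2
\end{equation}
for $z\in D([0,t],\eta_0)$ and $\|\Delta\|\le\delta_0$. When $\|\Delta\|>\delta_0$, $I(\rho)$ is bounded below, while $J=O(\delta+\eta_0)$ from above if $|R|\le\delta$. So, decreasing $\eta_0$ and $\gamma$, we may fix $\delta>0$ such that \eqref{eq:gap} holds for all pairs with $|R|\le\delta$. Call these pairs \emph{near}.

Write $|\cZ(z)|^2=\cN(z)+\cF(z)$, where $\cN$ is the contribution of near pairs. The fraction of pairs with distribution $\rho$ is at most $\e^{-nI(\rho)}$, and at most $Cn^{-(q^2-1)/2}\e^{-nI(\rho)}$ when $\|\Delta\|$ is small. Summing \eqref{eq:gap} gives $|\E\cN(z)|=O(1)$. It also shows that, for real $x\in[0,t]$ and any $\delta'>0$, near pairs that are not $\delta'$-balanced have exponentially small expected weight, uniformly in $x$.

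\emph{Step 2: Real parameters.}
Take $c_1$ from Lemma~\ref{lem:overlap}, and define $\cE_x$ with $\eps=c_1/2$. Then $\QQ_d(\cE_x)\to1$ and $\E[\cF(x)\one_{\cE_x}]\le\e^{-c_1n/2}$. By Markov's inequality and Step~1, for each $\delta'>0$ the difference $\cZ(x)^2-\cZ^{(2)}_{\delta'}(x)$ is w.h.p.\ exponentially small. With \eqref{eq:lower}, this verifies the hypothesis of Lemma~\ref{lem:tail} for $r=2$ and small $\delta'$. That lemma, \eqref{eq:tilt} and Step~1 give $c_2>0$, independent of $x\in[0,t]$, with
\begin{equation}\label{eq:real}
 \E[\cF(x)\one_{\cE_x}]+\E[\cN(x)\one_{\cE_x^c}]\le\e^{-c_2n}.
\end{equation}

\emph{Step 3: Complex parameters.}
Let $\eta<\eta_0$, and let $\cE$ be the intersection of the $\cE_x$ over the finitely many multiples $x$ of $\eta$ in $[0,t]$. Given $z\in D([0,t],\eta)$, let $x$ be the largest such multiple not exceeding $\max(0,1-|1-z|)$. Then $|z-x|\le3\eta$ and $|1-z|\le(1+\eta)(1-x)$. Treating zero and nonzero values of $\psi_e$ separately, we get $|1+zg_e|\le(1+C\eta)(1+xg_e)$. Hence
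\[
 |\cF(z)|\le(1+C\eta)^{2|G|}\cF(x),\qquad |\cN(z)|\le(1+C\eta)^{2|G|}\cN(x).
\]
The Poisson formula gives $\E[(1+C\eta)^{4|G|}\cN(x)]\le\e^{C'\eta n}\E\cN(x)$. By \eqref{eq:real} and Cauchy--Schwarz,
\[
 \E[|\cZ(z)|^2\one_{\cE_x}]\le|\E\cN(z)|+\E[|\cN(z)|\one_{\cE_x^c}]+\E[|\cF(z)|\one_{\cE_x}]\le O(1)+\e^{(C''\eta-c_2/2)n}.
\]
The constants do not depend on $\eta$, so we may take $\eta<c_2/(2C'')$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:general} and~\ref{thm:potts}}

\begin{proof}[Proof of zero-freeness in Theorem~\ref{thm:general}(1)]
Let $D=D([0,t],\eta)$ with $\eta$ small. By Lemma~\ref{lem:second}, the mean-value inequality and Montel's theorem, $\cZ_G$ is tight in the space of holomorphic functions on $D$. This remains true after conditioning on simplicity. We identify the limit.

Expand $\cZ_G(z)=\sum_{S\subseteq G}z^{|S|}q^{-n}\sum_\sigma\prod_{e\in S}g_e(\sigma)$. By (SYM), $S$ contributes nothing unless each of its constraints has at least two slots whose variables occur more than once in $S$. For fixed $L$, w.h.p.\ no connected set of at most $2L$ constraints contains two cycles of the incidence graph. The contributing sets of size at most $L$ are then disjoint unions of cycles, and
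\begin{equation}\label{eq:cycles}
 \cZ_G(z)\equiv\prod_{C:\,|C|\le L}(1+\delta_Cz^{|C|})\pmod{z^{L+1}}.
\end{equation}
Here $|C|$ counts constraints, and $\delta_C$ is the trace of the product of the operators $\Phi$ around $C$. Note that $1+\delta_C\ge0$, since it is the trace of a product of stochastic matrices.

By the usual factorial moment computation, the short cycles under $\QQ_d$ converge to a Poisson process. It has mean $\lambda_\ell=(d(k-1))^\ell/(2\ell)$ at length $\ell$, and the operators around a cycle are independent copies of $\Phi$. Thus $\E\delta_C=\tr\bar\Phi^\ell$ and $\E\delta_C^2=\tr\Xi^\ell\le q^2\kappa^\ell$. Simplicity deletes the cycles of length $1$, and those of length $2$ if $k=2$. For the resulting process put $Y_\ell=\sum_{|C|=\ell}\delta_C-\lambda_\ell\tr\bar\Phi^\ell$ and
\[
 \mathcal W(z)=\det\bigl(\mathrm{Id}-d(k-1)z\bar\Phi\bigr)^{-1/2}\exp\Bigl(\sum_\ell Y_\ell z^\ell\Bigr)\prod_C(1+\delta_Cz^{|C|})\,\e^{-\delta_Cz^{|C|}}.
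\]
By Lemma~\ref{lem:KS} we can choose $r_0>t$ with $r_0^2d(k-1)\kappa<1$. For $\ell\ge3$ we have $\E Y_\ell^2\le q^2\lambda_\ell\kappa^\ell$. So $\sum_\ell|Y_\ell|r_0^\ell$ and $\sum_C\delta_C^2r_0^{2|C|}$ are almost surely finite. Also $\bar\Phi$ is negative semidefinite, so the determinant factor is holomorphic and nonzero for $\Re z>-1/(d(k-1))$. Hence $\mathcal W$ is holomorphic on $D$, and it vanishes only where some $1+\delta_Cz^{|C|}$ does.

As a power series, $\mathcal W$ equals $\prod_C(1+\delta_Cz^{|C|})$. By \eqref{eq:cycles}, every subsequential limit of $\cZ_G$ has the same law of Taylor coefficients as $\mathcal W$. Since $D$ is connected, $\cZ_G$ converges in distribution to $\mathcal W$.

Finally, $|\delta_C|\le q\max_\psi\|\Phi\|^{|C|}$, and $t\max_\psi\|\Phi\|<1$ because $t<1$ or the model is nondegenerate. So for small $\eta$ only finitely many cycle types could have a zero in $D$. None has a zero on $[0,t]$, since $\delta_C\ge-1$, with strict inequality in nondegenerate models. After shrinking $\eta$, $\mathcal W$ is almost surely zero-free on $D$. Having no zero on a compact set is an open condition, so w.h.p.\ $\cZ_G$ has no zero in $D([0,t],\eta/2)$.
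\end{proof}

For the remaining assertions, let $f$ be holomorphic on $D([0,t],\eta)$ with $f(0)=0$ and $\Re f\le M$. By \cite[Lemma~2.2.3]{Bar16}, some polynomial $\chi$ with $\chi(0)=0$ and $\chi(1)=t$ maps a disk of radius $\varrho>1$ about $0$ into this region. It may be taken to be rational when $t$ is. Carath\'eodory's inequality bounds the $j$th coefficient of $f\circ\chi$ by $2M\varrho^{-j}$. Hence
\begin{equation}\label{eq:barv}
 \Bigl|f(t)-\sum_{j\le L}[z^j](f\circ\chi)\Bigr|=O(M\varrho^{-L}),
\end{equation}
and the sum is a fixed linear combination of the first $L$ coefficients of $f$.

\begin{proof}[Proof of the rest of Theorem~\ref{thm:general}]
For part~(2), take $f=n^{-1}\log\cZ_G$. Then $M=O(1)$ w.h.p. Each coefficient of $f$ tends to $0$ in probability by \eqref{eq:cycles}, which did not use replica symmetry. Let $n\to\infty$ and then $L\to\infty$ in \eqref{eq:barv}.

For the algorithm, take $f=\log\cZ_G$. By tightness we may take $M=\log n$, so $L=O(\log((\log n)/\eps))$ suffices. As in~\cite{PR17}, M\"obius inversion gives
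\[
 \log\cZ_G=\sum_{S\subseteq G\text{ connected}}\ \sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\log\cZ_{S'},
\]
and the inner sum is $O(z^{|S|})$. Counting spanning trees, the expected number of connected sets of $j$ constraints under $\QQ_d$ is at most $(m^j/j!)\,j^{j-2}(k^2/n)^{j-1}\le nC^j$. So w.h.p.\ there are at most $n(2C)^j\log n$ of them for every $j$, and the maximum degree is at most $\log n$. Listing those with $j\le L$ and evaluating each term by brute force takes time $n\,\e^{O(L)}(\log n)^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:potts}]
For $k=2$, the graph of $\mathcal G(n,d)$ is $G(n,d/(n+d))$, which is within $o(1)$ of $G(n,d/n)$ in total variation. Put $\kappa_\beta=-(1-\beta)/(q-1+\beta)$. For $\beta'\in[0,1)$, the weight $\psi(a,b)=1+\kappa_{\beta'}(q\one_{a=b}-1)$ satisfies (SYM) and (BAL), and
\[
 Z_{G,q}(\beta)=q^n\Bigl(\frac{q-1+\beta}q\Bigr)^{|E(G)|}\cZ_G(\kappa_\beta/\kappa_{\beta'}).
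\]
For (1), choose a replica symmetric $\beta'<\beta_0$, and apply Theorem~\ref{thm:general}(1) with $d_0=d$ and $t=\kappa_{\beta_0}/\kappa_{\beta'}<1$. For (2), take $\beta'=0$, $t=1$ and a replica symmetric $d_0>d$. Sharpness is Theorem~\ref{thm:general}(2) with $\beta'=\beta_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:regular}]
Let $f=\log Z_G-n\phi$, where $\phi$ is the Bethe free energy. The variable is the tree density $\alpha$ for the hardcore model and $1-\beta$ for the Potts model. By \cite[Theorems~1.2 and~1.4]{CWZ26}, w.h.p.\ $f$ is holomorphic on a fixed neighborhood of the segment from $0$ to the target. The enumeration of~\cite{PR17} gives $L$ coefficients in time $n\,\e^{O(L)}(\log n)^{O(1)}$. By \eqref{eq:barv} and compactness, it suffices to show that w.h.p.\ $\Re f\le\log n$ near each point of the segment.

Near a point other than $0$, the proof of \cite[Theorem~5.1]{CWZ26} provides a disk and events of probability $1-o(1)$ on which $\e^f$ has uniformly bounded second moment. The mean-value inequality then gives the bound.

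Near $0$, the cluster expansion writes the $j$th coefficient of $\log Z_G$ as a sum over vertices $v$ of terms bounded by $C^j$, each determined by the ball of radius $j$ about $v$. When this ball is a tree, the term is the $j$th coefficient of $\phi$, because $\phi$ is the limiting free energy near this endpoint. The expected number of other vertices is at most $C^j$. So the $j$th coefficient of $f$ has expected modulus at most $2C^{2j}$, and $\sup|f|$ has bounded mean on a small disk.
\end{proof}

\section{Dense Zeros of the Hardcore Model}\label{sec:dense}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
The zeros of independence polynomials of graphs are dense in $\mathbb C$~\cite{BHN04}, and the independence polynomial of a connected graph divides that of a tree~\cite{Ben18}. So there are a tree $T$ and $\lambda_0\in U$ with $Z_T(\lambda_0)=0$. For every $d>0$, w.h.p.\ $T$ is a component of $G(n,d/n)$. This proves the first assertion.

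For the second, form $T^*$ from copies $T_1,T_2$ of $T$ and adjacent new vertices $a,a'$, by joining $a$ to a vertex of $T_1$ and $a'$ to a vertex of $T_2$. Suppose a graph $H$ contains $T^*$ as an induced subgraph attached to the rest only at $a$. Deleting $a$ leaves $T_1$ as a component. Deleting $a$ and its neighbors leaves $T_2$ as a component. Splitting on whether $a$ is occupied gives $Z_H(\lambda_0)=0$.

If $d>1$, expose the graph on $(1-\gamma)n$ vertices, where $(1-\gamma)d>1$. It has a giant component w.h.p. Count the induced copies of $T^*$ on the other vertices whose only outgoing edge joins $a$ to this component. The count has mean $\Theta(n)$ and variance $O(n)$, so it is positive w.h.p.
\end{proof}

\section{Counting for the Hardcore Model}\label{sec:hc}

Fix $\delta\in(0,1)$, take $d$ large in terms of $\delta$, and put $p=d/n$ and $b_s=(1-p)^s$. Define $\alpha_*$ by $d\alpha_*/2=\log(\e/\alpha_*)-\delta$. Then
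\begin{equation}\label{eq:astar}
 d\alpha_*=2\log d-2\log\log d+2-2\log2-2\delta+o_d(1),\qquad
 \alpha_*\e^{d\alpha_*}=\bigl(\tfrac12\e^{2-2\delta}+o_d(1)\bigr)\frac d{\log d}.
\end{equation}
Call $(N,s)$ \emph{admissible} if $(1-d^{-2})n\le N\le n$ and $0\le s\le\alpha_*n$. For such pairs $b_s\ge d^{-2}$.

For a graph $H$ on $N$ vertices, $\Gamma[v]$ is the closed neighborhood of $v$, and $\av{f}$ is the average of $f$ over the vertices. Let $I,I'$ be independent uniformly random independent sets of size $s$. Put
\[
 x_s(H,v)=\Pr[v\in I],\qquad
 w_s(H)=\av{\Pr[I\cap\Gamma[\cdot]=\emptyset]}=\frac{(s+1)\,i_{s+1}(H)}{N\,i_s(H)}.
\]
If $i_s(H)=0$, set $x_s=s/N$. Thus $\av{x_s}=s/N$ always.

\subsection{A Priori Estimates}

\begin{definition}
$H$ is \emph{$s$-good} if $i_s(H)>0$, \ $\E(1-p)^{-|I\cap I'|}\le2$, and $0.99\le w_s(H)/b_s\le1.01$.
\end{definition}

Since $\E|I\cap I'|=N\av{x_s^2}$, Jensen's inequality gives $\av{x_s^2}\le1/d$ for good graphs with $(N,s)$ admissible.

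\begin{lemma}\label{lem:good}
Uniformly over admissible $(N,s)$, with probability at least $1-\e^{-cn}$ the graph $H\sim G(N,p)$ is $s$-good and satisfies $i_s(H)\ge\exp(-d^{-2.2}N)\,\E i_s$.
\end{lemma}

The proof follows Frieze's combination of second moments and concentration~\cite{Fri90}. It is close to the quantitative planting argument of Coja-Oghlan and Efthymiou~\cite{CE15}, but we need an error exponent smaller than $d^{-2}$.

\begin{proof}
Put $d'=pN$ and $\ell=\lceil d^{-9/4}N\rceil$. Let $\alpha$ be $s/N$ or $(s+\ell)/N$, and $\Lambda=\log(\e/\alpha)$. In both cases $\alpha\le2\log d/d$ and $d'\alpha/2\le\Lambda-\delta/2$. Two uniform sets of size $\alpha N$ share $uN$ points with probability at most $N^{O(1)}\e^{-NJ(u)}$, where
\[
 J(u)=h(u,\alpha^2)+2h(\alpha-u,\alpha(1-\alpha)),\qquad h(a,b)=a\log\tfrac ab-a+b\ge(\sqrt a-\sqrt b)^2.
\]

\emph{Step 1: Large overlaps.} We claim that
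\begin{equation}\label{eq:large}
 J(u)-d'u^2/2\ge\delta/(20d)\qquad\text{for }1/(2d')\le u\le\alpha.
\end{equation}
If $u\le\alpha/2$, then $J(u)\ge u\log(u/(\e\alpha^2))\ge0.9\,u\log d$, while $d'u^2/2\le0.5\,u\log d$. If $u=(1-y)\alpha$ with $y\le1/2$, then
\begin{align*}
 \frac{J(u)-d'u^2/2}\alpha&\ge y(1-y)\Lambda+(1-y)\log(1-y)+2y\log y+\frac\delta2(1-y)^2-2\alpha\\
 &\ge y(\Lambda/2-1)+2y\log y+\delta/8-2\alpha .
\end{align*}
The minimum over $y$ of the first two terms tends to $0$ as $d\to\infty$. So the right side is at least $\delta/10$. Since $\alpha\ge1/(2d)$, \eqref{eq:large} follows.

\emph{Step 2: Second moment.} Take $\alpha=(s+\ell)/N$ and $Y=i_{s+\ell}(H)(1-\alpha^2)^{-|E(H)|}$. Independence of the edges gives $\E Y=\Theta\bigl(\binom N{s+\ell}\bigr)$ and
\[
 \frac{\E Y^2}{(\E Y)^2}\le N^{O(1)}\e^{N\max_u\Psi(u)},\qquad
 \Psi(u)=\frac{d'(u^2-\alpha^4)}{2(1-\alpha^2)^2}-J(u).
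\]
For $u\ge1/(2d')$, \eqref{eq:large} gives $\Psi(u)<0$, since $d\alpha^4=o(1/d)$. For smaller $u$ put $v=\sqrt u-\alpha$. Then $u^2-\alpha^4=4\alpha^3v+v^2(u+2\alpha\sqrt u+3\alpha^2)$ and $J(u)\ge v^2$. Hence $\Psi(u)\le3d\alpha^3|v|-v^2/2\le d^{-3.9}$.

By Paley--Zygmund, $Y\ge\E Y/2$ with probability at least $2\exp(-d^{-3.8}N)$. By Chernoff's bound, $|E(H)|>d'N/2+N/d$ has probability at most $\exp(-d^{-3}N/2)$. Therefore the event
\[
 \mathcal A=\{i_{s+\ell}(H)\ge M\},\qquad M=\exp(-d^{-2.8}N)\,\E i_{s+\ell},
\]
has probability at least $\exp(-d^{-3.8}N)$.

\emph{Step 3: Concentration.} Let $\mathcal B=\{i_s(H)<M/(2\binom N\ell)\}$. View $H$ as $N$ independent coordinates, the $v$th listing the edges from $v$ to earlier vertices. For $H'\in\mathcal A$ put $a_v=x_{s+\ell}(H',v)$, so that $\sum a_v^2\le s+\ell$.

Suppose $H$ differs from $H'$ on a set $S$ of coordinates with $\sum_{v\in S}a_v\le\ell/2$. Then at least half of the independent $(s+\ell)$-sets of $H'$ meet $S$ in at most $\ell$ vertices. Each of them contains an $s$-set avoiding $S$, which is independent in $H$. Each $s$-set arises at most $\binom N\ell$ times, so $H\notin\mathcal B$.

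Thus every point of $\mathcal A$ has convex distance at least $\ell/(2\sqrt{s+\ell})$ from $\mathcal B$. Talagrand's inequality~\cite{Tal95} gives
\[
 \Pr(\mathcal A)\Pr(\mathcal B)\le\exp\Bigl(-\frac{\ell^2}{16(s+\ell)}\Bigr)\le\exp(-d^{-3.6}N).
\]
So $\Pr(\mathcal B)\le\e^{-cn}$. Both $\binom N\ell$ and $\E i_s/\E i_{s+\ell}$ are at most $d^{3\ell}$, and the lower bound on $i_s(H)$ follows.

\emph{Step 4: Goodness.} Take $\alpha=s/N$. By \eqref{eq:large}, the expected number of pairs of independent $s$-sets with overlap at least $1/(2p)$ is at most $N^{O(1)}\e^{-\delta N/(20d)}(\E i_s)^2$. By Markov's inequality and the lower bound on $i_s$, with probability $1-\e^{-cn}$ they form an exponentially small fraction of all pairs. Then $\E(1-p)^{-|I\cap I'|}\le\e^{1/2}+o(1)\le2$.

Given that a fixed $s$-set is independent, the number of $v$ with $\Gamma[v]$ disjoint from it is $\mathrm{Bin}(N-s,b_s)$. This deviates from its mean by $0.5\%$ with probability at most $2\exp(-c_0d^{-2}N)$, for an absolute constant $c_0$. Since $c_0d^{-2}$ is much larger than $d^{-2.2}$, the same comparison gives the bounds on $w_s$.
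\end{proof}

\subsection{A Contracting Recursion}
Define
\[
 \Pi_s(H,v)=\frac{i_s(H-\Gamma[v])}{i_s(H-v)},\qquad r_s(H,v)=\frac{i_{s-1}(H-\Gamma[v])}{i_s(H-v)},\qquad r_0=0.
\]
Let $u_1,\dots,u_D$ be the neighbors of $v$ in any order, and $H_j=H-v-u_1-\dots-u_{j-1}$. When the denominators are nonzero,
\begin{equation}\label{eq:exact}
\begin{gathered}
 x_s=\frac{r_s}{1+r_s},\qquad \Pi_s(H,v)=\prod_{j=1}^D\bigl(1-x_s(H_j,u_j)\bigr),\\
 w_s=\Bigl\langle\frac{\Pi_s}{1+r_s}\Bigr\rangle,\qquad r_{s+1}(H,v)=\frac{s+1}{N-1}\,\frac{\Pi_s(H,v)}{w_s(H-v)}.
\end{gathered}
\end{equation}
We set undefined ratios to $0$ and cap $r_s$ at $d^2$. Neither convention has an effect on good graphs. Suppose $H-v$ is $s$-good and the edges at $v$ are random. Since $\Pi_s$ is the probability that a random independent $s$-set of $H-v$ misses the neighbors of $v$,
\begin{equation}\label{eq:Pi}
 \E[\Pi_s\mid H-v]=b_s,\qquad \E[\Pi_s^2\mid H-v]\le2b_s^2 .
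\end{equation}

Given any table of estimates $\hat r_s(H,v)\in[0,d^2]$, define a new table $T\hat r$ by $(T\hat r)_0=0$ and
\begin{equation}\label{eq:T}
\begin{aligned}
 \hat x_s&=\frac{\hat r_s}{1+\hat r_s},\qquad
 \tilde x_s=\frac sN+\frac{\hat x_s-\av{\hat x_s}}{\sqrt{\max\{1,\,d(\av{\hat x_s^2}-\av{\hat x_s}^2)\}}},\\
 \hat\Pi_s(H,v)&=\Bigl[\frac1{D!}\sum_{\text{orders}}\ \prod_{j=1}^D\bigl(1-\tilde x_s(H_j,u_j)\bigr)\Bigr]_{[0,1]},\\
 \hat w_s&=\max\Bigl\{\frac{b_s}2,\Bigl\langle\frac{\hat\Pi_s}{1+\hat r_s}\Bigr\rangle\Bigr\},\qquad
 (T\hat r)_{s+1}(H,v)=\frac{s+1}{N-1}\,\frac{\hat\Pi_s(H,v)}{\hat w_s(H-v)} .
\end{aligned}
\end{equation}
The brackets denote clipping to $[0,1]$. The vector $\tilde x_s$ is the Euclidean projection of $\hat x_s$ onto the convex set of vectors with mean $s/N$ and variance at most $1/d$. Its entries lie in $[-1,2]$, and those of $T\hat r$ lie in $[0,d^2]$. After a deletion, vertices are relabeled in increasing order. On graphs with $N<(1-d^{-2})n$, we let $\hat r$, $\tilde x$ and $\hat\Pi$ be $0$ and $\hat w_s=b_s$.

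With $\omega=1+1/d$, $H\sim G(N,p)$ and $v$ uniform, put
\[
 \|f\|^2=\max_{(N,s)\text{ admissible}}\omega^{N-n}\,\E f_s(H,v)^2 .
\]
Write $a\lesssim b$ for $a\le b+\e^{-cn}$.

Two kinds of exceptional events contribute only such negligible terms, since all quantities are bounded by $C^{D+1}$. The first is that one of the graphs involved is not good, which Lemma~\ref{lem:good} covers. The second is that a deletion leaves the admissible range. In that case either the weight $\omega^{N-n}$ is exponentially small, or $D=\Omega(n)$. We discard both kinds below.

\begin{lemma}[Contraction]\label{lem:contract}
$\|T\hat r-r\|\lesssim\frac14\|\hat r-r\|$.
\end{lemma}

\begin{proof}
Let $\eps=\|\hat r-r\|$. On good graphs $x_s$ lies in the convex set above, so $\|\tilde x-x\|\lesssim\eps$.

\emph{Step 1: The product.} We show that
\begin{equation}\label{eq:prod}
 \|(\hat\Pi-\Pi)/b\|\lesssim d^{0.6}\eps .
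\end{equation}
By Jensen's inequality we may drop the clipping and use one uniformly random order. Condition on $D$. Then $H_j\sim G(N-j,p)$, and $u_j$ is uniform in $H_j$ given $H_1,u_1,\dots,u_{j-1}$. Put
\[
 y_j=1-x_s(H_j,u_j),\quad \hat y_j=1-\tilde x_s(H_j,u_j),\quad P_j=\prod_{i\le j}y_i,\quad \Delta_j=\prod_{i\le j}\hat y_i-P_j .
\]
Both $y_j$ and $\hat y_j$ have conditional mean exactly $m_j=1-s/(N-j)$. So in
\[
 \Delta_j=m_j\Delta_{j-1}+\bigl[\Delta_{j-1}(\hat y_j-m_j)+P_{j-1}(\hat y_j-y_j)\bigr]
\]
the bracket has conditional mean zero. With $\alpha=s/n$ and $\gamma=1-1.97\alpha+2/d$, we obtain
\begin{equation}\label{eq:forward}
 \E\Delta_j^2\le\gamma\,\E\Delta_{j-1}^2+2\,\E[P_{j-1}^2(\hat y_j-y_j)^2].
\end{equation}

To bound the last term, read the deletions backwards. Given all the $u$'s and $H_{i+1}$, the graph $H_i$ arises by adding $u_i$ with fresh random edges. We have $y_i=1/(1+Y)$ with $Y=r_s(H_i,u_i)$. If $s\ge1$ and $H_{i+1}$ is $(s-1)$-good, then \eqref{eq:exact} and \eqref{eq:Pi} give $\E Y\ge\alpha'/1.01$ and $\E Y^2\le3\alpha'^2$, where $\alpha'=s/(N-i-1)\ge\alpha$. Since $(1+Y)^{-2}\le1-2Y+3Y^2$, the conditional mean of $y_i^2$ is at most $\gamma$. This is trivial for $s=0$.

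The factors $y_{i+1},\dots,y_{j-1}$ and $\hat y_j-y_j$ are determined by $H_{i+1}$ and the $u$'s. Integrating out the edges of $u_1,\dots,u_{j-1}$ in turn therefore bounds the last expectation in \eqref{eq:forward} by $\gamma^{j-1}\E(\hat y_j-y_j)^2$, up to negligible terms. Iterating \eqref{eq:forward} gives, up to negligible terms,
\[
 \omega^{N-n}\,\E\Delta_D^2\le2\omega D(\gamma\omega)^{D-1}\eps^2 .
\]
Now $D\sim\mathrm{Bin}(N-1,p)$, $\gamma\omega-1\le-1.97\alpha+4/d$ and $ps\le2\log d$. Hence, with an absolute constant $C_0$,
\[
 \E[D(\gamma\omega)^{D-1}]\le d\,\e^{p(N-2)(\gamma\omega-1)}\le C_0d\,\e^{-1.97ps}\le2C_0d^{1.06}b_s^2 .
\]
This proves \eqref{eq:prod}.

\emph{Step 2: The normalization.} Let $(N,s+1)$ be admissible. On good graphs,
\[
 |\hat w_s-w_s|\le\av{|\hat\Pi_s-\Pi_s|}+\Bigl\langle\frac{\Pi_s}{1+r_s}\,|\hat r_s-r_s|\Bigr\rangle,\qquad
 \frac{\Pi_s}{1+r_s}=\frac{Nw_s}{s+1}\,x_{s+1}.
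\]
Use $\av{x_{s+1}^2}\le1/d$, Cauchy--Schwarz and \eqref{eq:prod}. The quantity $\frac{s+1}N(\hat w_s-w_s)/b_s$, over these pairs, has norm $\lesssim(2d^{-0.4}\log d+2d^{-1/2})\eps\le d^{-0.35}\eps$.

\emph{Step 3: The new odds.} On good graphs,
\[
 |(T\hat r)_{s+1}-r_{s+1}|\le\frac{s+1}{N-1}\Bigl(2\,\frac{|\hat\Pi_s-\Pi_s|}{b_s}+3\,\frac{\Pi_s}{b_s}\,\frac{|\hat w_s-w_s|(H-v)}{b_s}\Bigr).
\]
Apply \eqref{eq:prod} to the first term. For the second, condition on $H-v$ and apply \eqref{eq:Pi} and Step~2. The total is $\lesssim d^{-0.3}\eps\le\eps/4$.
\end{proof}

\subsection{Computing the Averages Locally}
Iterating $T$ directly would take quasipolynomial time, because it contains averages of the three functions
\[
 f_1=\hat x,\qquad f_2=\hat x^2,\qquad f_3=\hat\Pi/(1+\hat r).
\]
We track these averages instead. The update is that of dynamic average consensus~\cite{ZM10}, and its effect resembles multilevel Picard iteration~\cite{EHJK21}. Yin and Zhang~\cite{YZ26} speed up a deletion recursion under a mean-square error in a different way, at high temperature.

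For a small constant $\tau$, let $A_N$ be a symmetric doubly stochastic matrix with $O_\tau(1)$ nonzero entries per row and norm at most $\tau$ on vectors of mean zero. Such matrices can be built in polynomial time for all large $N$~\cite{Alo21}. Start with $\hat r^0=0$. In round $j$, compute $\hat r^{j+1}$ from $\hat r^j$ by \eqref{eq:T}, but replace each average $\av{f_i^j}$ by the value, clipped to $[0,1]$, of
\[
 S_i^j=A_N\bigl(S_i^{j-1}+f_i^j-f_i^{j-1}\bigr),\qquad S_i^{-1}=f_i^{-1}=0 .
\]
Here $A_N$ acts on the vertex argument. The value is read at the current vertex. For the average over $H-v$, it is read at the vertex numbered $\min(v,N-1)$, whose law given $H-v$ is at most twice the uniform law.

\begin{lemma}\label{lem:local}
If $\tau$ is small enough in terms of $d$, then $\|f_3^j-\Pi/(1+r)\|\le C2^{-j}$ for $j\le c'n$, where $c'>0$. On a uniformly rooted $G(N,p)$, any entry of round $j$ can be computed in expected time $C^jn^{O(1)}$.
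\end{lemma}

\begin{proof}
Let $\eps_j=\|\hat r^j-r\|$, $\eta_j=\sum_{i\le2}\|S_i^j-\av{f_i^j}\|$ and $\eta_j'=\|S_3^j-\av{f_3^j}\|$. By induction $\av{S_i^j}=\av{f_i^j}$. Therefore
\[
 \eta_j\le\tau\Bigl(\eta_{j-1}+\sum_{i\le2}\|f_i^j-f_i^{j-1}\|\Bigr),\qquad
 \eta_j'\le\tau\bigl(\eta'_{j-1}+\|f_3^j-f_3^{j-1}\|\bigr).
\]
Each formula in \eqref{eq:T} is Lipschitz in its inputs, with a constant depending on $d$. For the product the constant is $2^D$ per factor. The degree $D$ is independent of $H-v$ and has all exponential moments. Comparing with the exact operator $T$ and using Lemma~\ref{lem:contract}, we get $C\ge1$, independent of $\tau$, with
\begin{gather*}
 \|f_1^j-x\|+\|f_2^j-x^2\|\lesssim C\eps_j,\qquad
 \|f_3^j-\Pi/(1+r)\|\lesssim C(\eps_j+\eta_j),\\
 \eps_{j+1}\lesssim\tfrac14\eps_j+C(\eta_j+\eta_j').
\end{gather*}
For small $\tau$, induction gives $\eps_j\le d^22^{-j}$ and $\eta_j,\eta_j'\le2^{-j}/C$, as long as $2^{-j}$ dominates the negligible terms. This proves the first claim. Rounding to $O(n)$ bits adds only negligible errors.

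Evaluate entries recursively, and compute the sum over orders by dynamic programming over subsets of the neighbors. Each round has a bounded number of stages, and each stage makes calls of three kinds:
\begin{itemize}
\item on the same graph, at the same root or at one of its $O(1)$ neighbors in $A_N$;
\item on $H-v$, rooted at $\min(v,N-1)$;
\item on $H-v-S$ rooted at $u$, where $S$ is a set of neighbors of $v$ and $u$ is another neighbor.
\end{itemize}
For each kind, the expected calls are dominated by a constant multiple of a mixture of uniformly rooted graphs $G(N',p)$. For the third kind the constant is $\E[D2^D]\le d\e^d$. So the expected number of calls grows by a constant factor per round.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hc}]
Estimate $w_s(G)$ by the full average $\av{f_3^j(G,\cdot)}$ at size $s$. Apply Lemma~\ref{lem:local}, Markov's inequality and a union bound over $s\le\alpha_*n$ and $2\log_2n\le j\le c'n$. W.h.p., for all these $s$ and $j$, the error is at most $2^{-j/2}$ and the time is at most $(2C)^jn^{O(1)}$. By Lemma~\ref{lem:good}, w.h.p.\ $w_s(G)\ge d^{-2}/2$ for all these $s$. Since
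\[
 i_s(G)=\prod_{s'<s}\frac{n\,w_{s'}(G)}{s'+1},
\]
a choice $j=O(\log(n/\eps))$ gives every $i_s(G)$ with $s\le\alpha_*n$ to relative error $\eps$. If $\eps$ is exponentially small in $n$, exhaustive enumeration already takes time $(n/\eps)^{O(1)}$.

For $Z_G(\lambda)$, put $\lambda_1=\e^{-\delta}\alpha_*\e^{d\alpha_*}$ and $s_0=\lceil(\alpha_*-\delta/(4d))n\rceil$. For $s=\alpha n\ge s_0$,
\[
 \lambda_1\,\E i_{s+1}/\E i_s\le\lambda_1\e^{-d\alpha}/\alpha\le\e^{-\delta/2}.
\]
Hence $\sum_{s>\alpha_*n}\lambda_1^s\,\E i_s\le C\e^{-\delta^2n/(8d)}\lambda_1^{s_0}\,\E i_{s_0}$. By Markov's inequality and the lower bound in Lemma~\ref{lem:good}, w.h.p.
\[
 \sum_{s>\alpha_*n}\lambda^si_s(G)\le\e^{-cn}\lambda^{s_0}i_{s_0}(G)
\]
for $\lambda=\lambda_1$, and therefore for all $0<\lambda\le\lambda_1$. So the terms with $s\le\alpha_*n$ approximate $Z_G(\lambda)$ to exponential accuracy. By \eqref{eq:astar}, running the argument with $\delta/20$ in place of $\delta$ gives the stated ranges.
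\end{proof}

\section{Conclusions and Open Problems}

For symmetric diluted models, zero-freeness is equivalent to replica symmetry away from the threshold, and counting takes time nearly linear in $n$. For the hardcore model on $G(n,d/n)$, rare finite subgraphs put zeros everywhere, yet counting remains tractable almost up to the independence number. We leave three questions.
\begin{itemize}
\item Can Theorem~\ref{thm:hc} be extended to the exact RSB threshold for each fixed $d$? Our proof needs large $d$ both for Lemma~\ref{lem:good} and for the contraction.
\item Random $k$-SAT does not satisfy (SYM). Does the mean-square recursion of Section~\ref{sec:hc} count its solutions up to condensation?
\item Can the exponent of $1/\eps$ in Theorem~\ref{thm:general} be made independent of the distance to the threshold?
\end{itemize}

\end{document}
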